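\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sh}{\mathsf{S}}
\newcommand{\del}{\partial}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Universality of Martin Theory\\ on Negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
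\maketitle

\begin{abstract}
On a Gromov hyperbolic space of bounded geometry, the Gromov boundary classifies the positive harmonic functions of every coercive operator. We determine what is possible without bounded geometry. In each dimension $n\ge4$, every metrizable Choquet simplex is the set of normalized positive harmonic functions on a complete simply connected manifold of sectional curvature $\le-1$, and any point of the simplex can be made the constant function. Hence the minimal Martin boundary can be any nonempty Polish space, with any Borel probability measure as harmonic measure. For a generic metric of this kind, all positive harmonic functions are constant.
\end{abstract}

\tableofcontents

\phantomsection\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}
Negative curvature is a classical source of harmonic functions. On simply connected complete manifolds of pinched negative curvature, Anderson \cite{And83} and Sullivan \cite{Sul83} solved the Dirichlet problem at infinity, and Anderson and Schoen \cite{AS85} represented each positive harmonic function by a unique measure on the sphere at infinity. Ancona \cite{Anc87,Anc90} traced this back to three properties: Gromov hyperbolicity, coercivity of the operator, and bounded geometry. Kemper and Lohkamp \cite{KL22} carried his theory over to metric measure spaces and reduced the third property to uniform local doubling, Poincar\'e and eigenvalue inequalities. In all these settings the Martin boundary is the Gromov boundary.

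We want to know what the first two properties imply by themselves. The basic case is the Laplacian on a complete simply connected $n$-manifold $M$ with $\sec\le-1$. Such a manifold is Gromov hyperbolic, its Gromov boundary is a sphere, and its spectrum starts at or above $(n-1)^2/4$ \cite{McK70}. Let $S_\Delta(M)$ be the set of positive harmonic functions with value $1$ at a basepoint, with the topology of locally uniform convergence. On any connected noncompact manifold this is a metrizable Choquet simplex containing the constant $1$. Its extreme points form the minimal Martin boundary, and the measure representing $1$ is the harmonic measure.

Our main result, Theorem~\ref{thm:main}, says that for $n\ge4$ the curvature bound adds no further restriction. \emph{For every nonempty metrizable Choquet simplex $\K$ and every $s^*\in\K$, there are a complete simply connected $n$-manifold $M$ with $\sec\le-1$ and an affine homeomorphism $\K\to S_\Delta(M)$ taking $s^*$ to $1$.} The manifold can be chosen stochastically complete, and its metric can be prescribed on an arbitrarily large ball. The minimal Martin boundary may thus be a finite set, a Cantor set or a Hilbert space, while the Gromov boundary is always $S^{n-1}$. The Martin boundary may also be a single point, and this turns out to be the generic case. Our method does not cover dimension three.

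\paragraph{Unbounded Curvature}
Greene and Wu \cite{GW79} conjectured that a Cartan--Hadamard manifold with $\sec\le-c/r^2$ near infinity carries nonconstant bounded harmonic functions, and Wu \cite{Wu83} asked whether $\sec\le-1$ even yields global coordinates of this kind. There are positive results when the curvature does not decrease too fast, see \cite{Hsu03,Ji19}. Ancona \cite{Anc94} and Borb\'ely \cite{Bor98} constructed manifolds with $\sec\le-1$ on which the Dirichlet problem at infinity cannot be solved. These are the closest predecessors of our examples. However, Arnaudon, Thalmaier and Ulsamer \cite{ATU09} showed that Borb\'ely's manifold has as many bounded harmonic functions as a pinched one, and they record the existence of a single nonconstant one under $\sec\le-1$ as an open problem. In our theorem there is none whenever $s^*$ is an extreme point.

Without a sign condition on the curvature, Liouville manifolds with a spectral gap appear in \cite{BC96}. The preprint \cite{Ope26} treats the parallel question for bounded holomorphic functions on K\"ahler manifolds with $\sec\le-1$. We know of no earlier example with $\sec\le-1$ whose Martin boundary is a point, and of no earlier realization theorem under this curvature bound.

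\paragraph{Focusing}
We build $M$ in layers. A rapidly growing warping function makes Brownian motion follow a deterministic flow. This idea, and the use of a flow which drags points sideways, come from \cite{Anc94,Bor98,ATU09}. Negative curvature requires a convex warping function, and the gradient flow of a convex function moves points apart, so the starting point remains visible at infinity.

The new ingredient is a pair of warping functions. The drift then follows the gradient of their product, whose level sets need not be convex. The first function drags a long arc onto an almost radial curve. The second pushes this curve along itself into a small disc, where we let the diffusion act again. Such a layer averages positive harmonic functions along a family of arcs, and it preserves functions of the transverse coordinates. By a suitable choice of the arcs, we can impose one linear inequality on all positive harmonic functions while finitely many chosen ones survive. The Hahn--Banach theorem and a projective limit then give the result. This last step is modeled on the realization of simplices by dimension groups and by minimal flows \cite{EHS80,Dow91}.

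\paragraph{Organization of the Paper}
Section~\ref{sec:transport} contains the analytic estimates. In Section~\ref{sec:balls} we attach a standard end to a negatively curved ball and choose coordinates on its boundary. The focusing layers are constructed in Section~\ref{sec:focus}. In Section~\ref{sec:real} we assemble them, prove the main theorem and discuss its consequences and limits.

\section{Transport Estimates}\label{sec:transport}
Throughout, $n\ge4$, $d:=n-2\ge2$ and $\T:=\R^d/\Z^d$. We fix a smooth nondecreasing function $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,1/3]$ and $\eta=1$ on $[2/3,\infty)$.

\subsection{Boundary Data}
Let $D$ be a compact connected Riemannian manifold with smooth boundary and an interior basepoint $o$. We write $H^+(D)$ for the strictly positive harmonic functions which are smooth up to the boundary, and $H_1^+(D)$ for those with $u(o)=1$. The Poisson kernel $P(x,\cdot)$ is a smooth positive probability density on $\del D$ which depends smoothly on the interior point $x$.

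\begin{lemma}[Boundary Data]\label{lem:bdry}
There is a constant $C=C(D,o)$ such that, for $u\in H_1^+(D)$ and $f\in C^2(\del D)$,
\[
\int_{\del D}u\le C\qquad\text{and}\qquad\Big|\int_{\del D}f\,\del_n u\Big|\le C\|f\|_{C^2}.
\]
\end{lemma}
\begin{proof}
The first bound holds because $P(o,\cdot)$ has a positive minimum. If $-\Delta v=1$ and $v|_{\del D}=0$, Green's formula gives $\int_Du=\int_{\del D}u|\del_nv|\le C$. Extend $f$ to $\tilde f$ with $\del_n\tilde f=0$ and $\|\tilde f\|_{C^2}\le C\|f\|_{C^2}$. Then $\int_{\del D}f\,\del_nu=-\int_Du\,\Delta\tilde f$.
\end{proof}

\subsection{Strong Drifts}
Let $Y$ be a closed Riemannian manifold or a compact interval. On $[0,T]\times Y$ we consider
\begin{equation}\label{eq:drift}
\del_t(\rho\,p\,\del_tU)+\sigma\big(\Div(a\nabla U)+VU\big)=0 ,
\end{equation}
where $\Div$ and $\nabla$ act on $Y$. Here $\rho,\sigma>0$ are continuous functions of $t$ alone with $\rho(0)=1$, $p$ is positive, $a$ is symmetric and positive definite, and $\rho p$, $\sigma a$, $\sigma V$ are smooth. We assume that, for each $t$,
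\begin{equation}\label{eq:coef}
\|p\|_{C^2(Y)},\ \|p^{-1}\|_{C^2(Y)},\ \|a\|_{C^1(Y)},\ \|a^{-1}\|_\infty,\ \|V\|_\infty\le C_0 .
\end{equation}
No bound on $t$-derivatives is required. The effect of the diffusion along $Y$ is measured by the increasing function
\[
\theta(\tau):=\int_0^\tau\frac{\d s}{\rho(s)}+\int_0^\tau\sigma(t)\int_t^\tau\frac{\d s}{\rho(s)}\,\d t .
\]

\begin{lemma}[Transport]\label{lem:transport}
Let $U>0$ be a smooth solution of \eqref{eq:drift} with
\begin{equation}\label{eq:init}
\int_YU(0,\cdot)\le C_0,\qquad\Big|\int_Yf\,p\,\del_tU(0,\cdot)\Big|\le C_0\|f\|_{C^2}
\end{equation}
for all $f\in C^2(Y)$ which vanish on $\del Y$ together with their first two derivatives. There is a $\theta_0(Y,C_0)>0$ such that, if $\theta(\tau)\le\theta_0$ and $\alpha\in C^2(Y)$ is supported in the interior of $Y$, then
\[
\Big|\int_Y\alpha\,\big(U(\tau,\cdot)-U(0,\cdot)\big)\Big|\le C(Y,C_0,\alpha)\,\theta(\tau).
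\]
\end{lemma}
\begin{proof}
Put $\chi:=1$ if $Y$ is closed. Otherwise we may assume $Y=[-1,1]$ and put $\chi(\xi):=(1-\xi^2)^3$. Let
\[
I(t):=\int_t^\tau\frac{\d s}{\rho(s)},\qquad G(t,\cdot):=\int_t^\tau\frac{\d s}{\rho(s)p(s,\cdot)} .
\]
By \eqref{eq:coef}, $G\ge I/C$ and $\|G(t,\cdot)\|_{C^2}\le CI(t)$. For $f=\chi$ or $f=\alpha$, multiply \eqref{eq:drift} by $\Gamma:=fG$ and integrate by parts. Since $\Gamma(\tau,\cdot)=0$ and $\rho p\,\del_t\Gamma=-f$, we obtain
\begin{equation}\label{eq:parts}
\int_Yf\,\big(U(\tau,\cdot)-U(0,\cdot)\big)=\int_Y(\Gamma p\,\del_tU)(0,\cdot)-\int_0^\tau\sigma\int_YU\big(\Div(a\nabla\Gamma)+V\Gamma\big)\,\d t .
\end{equation}
The first term on the right is at most $CI(0)\le C\theta(\tau)$ in absolute value.

For $f=\chi$ we claim that $\Div(a\nabla\Gamma)+V\Gamma\ge-CI\chi$. This is clear for closed $Y$. On the interval, the left side is at least $aG\chi''-CI(|\chi'|+\chi)$. Near the endpoints $\chi''$ is positive and dominates any fixed multiple of $|\chi'|$, and elsewhere $\chi$ is bounded below. This proves the claim.

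Apply \eqref{eq:parts} at all times up to $\tau$. It shows that $m:=\max_{t\le\tau}\int_Y\chi\,U(t,\cdot)$ satisfies $m\le C+C\theta(\tau)+C\theta(\tau)m$, so $m\le C$ if $\theta_0$ is small. For $f=\alpha$ we have $|\Div(a\nabla\Gamma)+V\Gamma|\le C(\alpha)I\chi$, and \eqref{eq:parts} gives the assertion.
\end{proof}

\subsection{Entrance Boundaries}
Where a strong drift ends, we shall meet the following degenerate equation.

\begin{lemma}[Regularity at a Wall]\label{lem:wall}
Let $U\ge0$ solve $\Div\big((y^{-1}-y)^d\,\nabla U\big)=0$ on $(-1,1)\times(1/2,1)$, and assume that $\int_{-1}^1U(x,y)\,\d x$ stays bounded as $y\uparrow1$. Then $U$ extends continuously to $[-1/8,1/8]\times\{1\}$, and
\[
|U(x,1)-U(0,1)|\le C|x|^\delta\,U(0,1)\qquad\text{for }|x|\le1/8,
\]
with $C,\delta>0$ depending only on $d$.
\end{lemma}
\begin{proof}
For $\zeta\in\R^{d+1}$ with $0<|\zeta|<1/2$, put $\tilde U(x,\zeta):=U(x,1-|\zeta|)$. Off the axis $\zeta=0$, this function solves $\Div(c\nabla\tilde U)=0$ in $\R^{d+2}$, with $c=(1+1/y)^d\in[2^d,3^d]$.

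The Harnack inequality on discs of radius $\tau/2$ and the integral bound give $U(x,1-\tau)\le C'/\tau$ for $|x|\le3/4$ and small $\tau$. Using the integral bound once more,
\[
\int_{|x|<3/4,\ |\zeta|<\epsilon}\tilde U^2\le C'\int_0^\epsilon\tau^{d-1}\,\d\tau\le C'\epsilon^2 .
\]
Hence the Caccioppoli inequality, with a cutoff containing the factor $\eta(|\zeta|/\epsilon)$, bounds the local energy of $\tilde U$ independently of $\epsilon$. The axis has codimension at least three, and so has zero capacity. Therefore $\tilde U$ is a $W^{1,2}_{\mathrm{loc}}$ weak solution across it for $|x|<3/4$. The assertion follows from the Harnack inequality and the H\"older estimate for uniformly elliptic equations in divergence form \cite[Theorems~8.20 and~8.22]{GT01}, whose constants do not involve $C'$.
\end{proof}

\section{Convex Balls}\label{sec:balls}
Put $c_n:=\max|\eta''|+2n\max|\eta'|$.

\begin{definition}[Convex Balls and Enlargements]\label{def:ball}
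A \emph{convex ball} is a Riemannian manifold $D$, diffeomorphic to the closed $n$-ball, with $\sec<-1$ and with all principal curvatures of $\Sigma:=\del D$ greater than $1$. It comes with an interior basepoint $o$.

An \emph{enlargement} of $D$ is a convex ball $D'$, obtained by attaching a collar to $\Sigma$ and extending the metric, which carries a smooth function $\chi:D'\to[0,1]$ such that $\chi=0$ near $D$, $\chi=1$ near $\del D'$, and $|\nabla\chi|,|\Delta\chi|\le c_n$.
\end{definition}

By Hessian comparison, the geodesic balls of a complete simply connected manifold with $\sec<-1$ are convex balls. An enlargement of an enlargement of $D$ is again an enlargement of $D$.

\subsection{Exponential Ends}
It is known that negative curvature can be extended across a convex boundary, see \cite{PV20}. We need a version with a prescribed cross section and a large parameter.

\begin{lemma}[Exponential End]\label{lem:end}
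Let $D$ be a convex ball and $\gamma$ a Riemannian metric on $\Sigma$. There are a number $R\ge3$, metrics $\gamma_r$ on $\Sigma$ with $\gamma_r=\gamma$ for $r\ge1$, and functions $F=F_L$ on $[0,\infty)$, such that for all large $L$ the following holds.
\begin{enumerate}
\item[(i)] The metric $g_L:=\d r^2+F^2\gamma_r$ on $[0,\infty)\times\Sigma$ extends that of $D$ smoothly. It satisfies $\sec<-1$ and $\Delta r\ge F'/F$.
\item[(ii)] $F$ is nondecreasing, $F(0)=1$, and $F=\frac L2e^{2(r-R)}$ for $r\ge R-1$.
\item[(iii)] $\int_0^\infty(1+r)F^{-1}\,\d r\to0$ as $L\to\infty$.
\end{enumerate}
Here $R$ and $\gamma_r$ do not depend on $L$.
\end{lemma}
\begin{proof}
Write the metric of $D$ near $\Sigma$ as $\d r^2+\gamma_r$ with $r\le0$, and extend the family smoothly so that $\gamma_r=\gamma$ for $r\ge1$. Let $\Sh=\frac12\gamma_r^{-1}\del_r\gamma_r$. For some $r_0\in(0,1)$, the metric $\d r^2+\gamma_r$ has $\sec<-1$ and $\Sh>1$ on $[0,r_0]$.

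Every $2$-plane has a $g_L$-orthonormal basis $X/F$, $aZ/F+b\,\del_r$, where $X,Z$ are $\gamma_r$-orthonormal and $a^2+b^2=1$. By the Gauss, Codazzi and Riccati equations, its curvature is
\begin{equation}\label{eq:sec}
\begin{split}
a^2\Big(F^{-2}\sec_{\gamma_r}(X,Z)&-\det\nolimits_{X,Z}\big(\Sh+\tfrac{F'}F\big)\Big)+2ab\,F^{-1}\mathsf C(X,Z)\\
&-b^2\Big\langle\big(\Sh'+\Sh^2+2\tfrac{F'}F\Sh+\tfrac{F''}F\big)X,X\Big\rangle .
\end{split}
\end{equation}
Here $\det_{X,Z}$ is the determinant of the restricted quadratic form, and the Codazzi term $\mathsf C$ does not depend on $F$. Moreover $\Delta r=(n-1)F'/F+\tr\Sh$.

Let $v(r):=A/r^2$ on $(0,1]$ with $A\ge4$, so that $v'+v^2\ge v^2/2$. Take $A$ so large that on $[r_0,1]$
\begin{equation}\label{eq:v}
\det\nolimits_{X,Z}(\Sh+v)\ge2,\qquad\Sh'+\Sh^2+2v\Sh+v'+v^2\ge2,\qquad(n-2)v+\tr\Sh\ge1 .
\end{equation}
Continue $v$ smoothly with $v\ge2$ and $v'+v^2\ge2$, so that $v=2$ for $r\ge R-1$ with some $R\ge3$. To do so, raise $v'$ to $-1$ on a short interval and keep it in $[-1,0]$ afterwards. Then \eqref{eq:v} holds on $[r_0,\infty)$. Define $E$ by $E'=vE$ and $E(R)=1/2$. It vanishes to infinite order at $0$. Put
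\[
F_L(r):=1-\eta(r-1)+LE(r).
\]
For large $L$ we have (ii), and (iii) follows by dominated convergence.

On $[0,r_0]$ we have $F\ge1$ and $F',F''\ge0$. Let $Q_0(a,b)$ be the expression \eqref{eq:sec} for $F\equiv1$. It is less than $-(a^2+b^2)$ for all $(a,b)\ne0$. Hence \eqref{eq:sec} is at most
\[
Q_0(a/F,b)-a^2(1-F^{-2})\det\nolimits_{X,Z}\Sh<-1 .
\]
Also $\Delta r\ge F'/F$ there. On $[r_0,\infty)$, we have $F^{-1}\to0$, $F'/F\to v$ and $F''/F\to v'+v^2$ uniformly as $L\to\infty$. So \eqref{eq:v} gives (i).
\end{proof}

We write $D_L:=D\cup([0,R]\times\Sigma)$ with the metric $g_L$.

\begin{corollary}[Radial Transport]\label{cor:radial}
For every $\alpha\in C^2(\Sigma)$,
\[
\sup_{u\in H_1^+(D_L)}\Big|\int_\Sigma\alpha\,\big(u(R,\cdot)-u(0,\cdot)\big)\,\d\vol_\gamma\Big|\longrightarrow0\qquad\text{as }L\to\infty .
\]
\end{corollary}
\begin{proof}
On $[0,R]\times\Sigma$ the Laplace equation has the form \eqref{eq:drift}, with $\rho=F^{n-1}$, $\sigma=F^{n-3}$, $V=0$, and with $p,a$ independent of $L$. Lemma~\ref{lem:bdry} on $D$ gives \eqref{eq:init}. As $F$ is nondecreasing, $\theta(R)\le(1+R)\int_0^RF^{-2}\,\d r\to0$. Apply Lemma~\ref{lem:transport}.
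\end{proof}

\subsection{Toral Collars}
We now choose the arcs along which harmonic functions will be averaged. Each arc will be distributed like a mixture of given densities, with weights that depend on the arc.

\begin{lemma}[Toral Collar]\label{lem:collar}
Let $h_1,\dots,h_m$ be smooth positive functions on $\Sigma\cong S^{n-1}$ with sum $1$, and let $\nu$ be a smooth signed density with $\int h_i\nu>0$ for all $i$. Let $\mathcal P$ be a set of continuous probability densities which is compact in the uniform norm, and let $\epsilon>0$. Then there are an embedding $\iota:[-6,6]\times\T\to\Sigma$ and smooth positive functions $\ell_1,\dots,\ell_m$ on $\T$ with sum $1$ such that, for $\Sigma_0:=\iota([2,3]\times\T)$,
\begin{enumerate}
\item[(i)] $\nu>0$ on the closure of $\Sigma\setminus\Sigma_0$;
\item[(ii)] $\int_2^3(\iota^*\nu)(\xi,w)\,\d\xi>0$ for every $w\in\T$;
\item[(iii)] $|\int_\Sigma(f-h_i)\,\varsigma|<\epsilon$ for all $\varsigma\in\mathcal P$, whenever $f:\Sigma\to[0,1]$ is continuous and $f(\iota(\xi,w))=\ell_i(w)$ for $\xi\in[2,3]$.
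\end{enumerate}
\end{lemma}
\begin{proof}
Since $\int\nu>0$, there is a closed round ball $B\subset\Sigma$ on which $\nu>0$. We take it so small that $\int_{\Sigma\setminus B}h_i\nu>0$ for all $i$ and $\int_B\varsigma<\epsilon/3$ for all $\varsigma\in\mathcal P$. The torus $\T$ embeds in $S^{n-1}$ as a hypersurface with a product neighborhood. Composing with a M\"obius transformation, we find an embedding $\iota_0:[-6,6]\times\T\to\Sigma$ such that $\iota_0((2,3)\times\T)$ contains the complement of the interior of $B$. The set $\Sigma_0:=\iota_0([2,3]\times\T)$ satisfies (i), and $\int_{\Sigma_0}h_i\nu>0$. We regard the $h_i$ as functions on $[-6,6]\times\T$ by means of $\iota_0$.

Choose smooth positive $1$-periodic functions $b_j$ of mean one, and smooth positive $1$-periodic functions $\ell_i^0$ with sum $1$, such that
\[
\sum_j\Big|\int_0^1\ell_i^0\,b_j-\delta_{ij}\Big|<\epsilon/3\qquad\text{for each }i .
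\]
For this it suffices to concentrate $b_j$ near $j/m$. Let $B_j$ be a periodic primitive of $b_j-1$, and let $e\in\R^d$ have rationally independent components. For a large integer $J$ and a large number $K$, put
\[
\iota(\xi,w):=\iota_0\Big(\xi,\ v+\frac1J\sum_jB_j(Jw_1)\,h_j(\xi,v)\,(1,0,\dots,0)\Big),\qquad v:=w+K\xi e .
\]
For fixed $\xi$, the resulting self-map of $\T$ translates $w_2,\dots,w_d$. Its first component has degree one in $w_1$, with derivative
\[
\sum_jb_j(Jw_1)\,h_j(\xi,v)+O(1/J),
\]
uniformly in $K$. So for large $J$ it is a diffeomorphism with this Jacobian. Thus $\iota$ is an embedding, and it gives the same set $\Sigma_0$. For $\varsigma\in\mathcal P\cup\{\nu\}$ we get
\[
(\iota^*\varsigma)(\xi,w)=\sum_jb_j(Jw_1)\,(h_j\,\iota_0^*\varsigma)(\xi,w+K\xi e)+o(1)\qquad\text{as }J\to\infty,
\]
uniformly in all other variables.

For continuous $f$, the integral $\int_2^3f(\xi,w+K\xi e)\,\d\xi$ tends to $\int_{[2,3]\times\T}f$ as $K\to\infty$, uniformly in $w$. This follows from the Riemann--Lebesgue lemma when $f$ is a trigonometric polynomial in $w$, and by approximation in general. The convergence is uniform on compact families of $f$. Therefore
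\[
\int_2^3(\iota^*\varsigma)(\xi,w)\,\d\xi=\sum_jb_j(Jw_1)\int_{\Sigma_0}h_j\,\varsigma+o(1)\qquad\text{as }J,K\to\infty,
\]
uniformly in $w$ and $\varsigma$. Taking $\varsigma=\nu$ gives (ii). Put $\ell_i(w):=\ell_i^0(Jw_1)$. If we multiply by $\ell_i$ and integrate over $\T$, we find $|\int_{\Sigma_0}(f-h_i)\varsigma|<\epsilon/3+o(1)$. The rest of $\Sigma$ lies in $B$ and contributes less than $\epsilon/3$. This proves (iii).
\end{proof}

\section{Focusing Layers}\label{sec:focus}
In this section we fix a convex ball $D$, an embedding $\iota:[-6,6]\times\T\to\Sigma$, and a metric $\gamma$ on $\Sigma$ with $\iota^*\gamma=\d\xi^2+|\d w|^2$. We attach the end of Lemma~\ref{lem:end}. In the coordinates $x:=L\xi$ and $y:=e^{-2(r-R)}$, its metric over the collar is, for $r\ge R-1$,
\[
g_L=\frac{\d x^2+\d y^2+L^2|\d w|^2}{4y^2}.
\]
We shall modify it in the region $y<1$. Gradients of functions of $(x,y)$ are Euclidean unless we say otherwise.

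\subsection{Convexity and Curvature}
Put $z:=x^2+y^2$. In the coordinates $(x,z)$ the hyperbolic geodesics of the upper half-plane are straight lines. We write $D^2k$ for the ordinary Hessian of a function $k$ in these coordinates, and we call $k$ \emph{convex} if $D^2k\ge0$. The following criterion is a form of the warped product construction of Bishop and O'Neill \cite{BO69}.

\begin{lemma}[Curvature of Warped Products]\label{lem:curv}
Let $k_1,\dots,k_d$ be smooth positive convex functions of $(x,y)$, with $\del_yk_j\le0$ and $\nabla k_i\cdot\nabla k_j\ge0$ for all $i,j$. Then
\begin{equation}\label{eq:metric}
g=\frac1{4y^2}\Big(\d x^2+\d y^2+L^2\sum_{j=1}^dk_j^2\,\d w_j^2\Big)
\end{equation}
has $\sec\le-4$.
\end{lemma}
\begin{proof}
The metric $4g$ is a multiply warped product over the hyperbolic plane $(\mathbb H,g_{\mathbb H})$, with warping functions $f_j=Lk_j/y$. Its curvature operator is block diagonal. The blocks are $-1$ on $\Lambda^2T\mathbb H$, $-f_j^{-1}\Hess_{\mathbb H}f_j$ on $T\mathbb H\wedge\del_{w_j}$, and $-g_{\mathbb H}(\d\log f_i,\d\log f_j)$ on $\del_{w_i}\wedge\del_{w_j}$.

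The functions $1/y$, $x/y$ and $z/y$ satisfy $\Hess_{\mathbb H}f=fg_{\mathbb H}$. Since $k_j/y$ is a $1$-homogeneous function of these three, the chain rule gives
\[
\Hess_{\mathbb H}(k_j/y)=(k_j/y)\,g_{\mathbb H}+y^{-1}D^2k_j\ge(k_j/y)\,g_{\mathbb H}.
\]
Furthermore,
\[
g_{\mathbb H}(\d\log f_i,\d\log f_j)=1-y\,\del_y\log k_i-y\,\del_y\log k_j+y^2\,\nabla\log k_i\cdot\nabla\log k_j\ge1 .
\]
So every block is at most $-1$.
\end{proof}

Assume $L\ge6$. Choose a smooth even convex function $\beta(x)$ with $\beta=0$ on $[-5L,5L]$, $\beta''\le1/2$ and $\beta(5L+3)>1$. Put
\[
y_*:=e^{-7L},\qquad q_*:=y_*^2,\qquad\psi:=1-y^2-\beta(x),\qquad\Psi:=\frac{\psi}{\cosh x},
\]
and let $\Omega$ be the compact set $\{\psi\ge0,\ y\ge y_*/2\}$. On $\Omega$ we have $0\le\psi<1$ and $|x|<5.5L$. Both functions decrease in $y$. Since $\beta'$ has the sign of $x$,
\begin{equation}\label{eq:acute}
\cosh x\;\nabla\psi\cdot\nabla\Psi=\beta'^2+\psi\beta'\tanh x+4y^2>0\qquad\text{on }\Omega .
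\end{equation}

We call a smooth function $f$ on $\Omega$ \emph{strictly quasi-convex} if $\d f\ne0$ and $D^2f>0$ on $\ker\d f$. This property is preserved under composition with functions of positive derivative. By compactness it implies
\begin{equation}\label{eq:finsler}
D^2f+\kappa\,\d f\otimes\d f>0\qquad\text{for all large }\kappa .
\end{equation}
The function $\psi=1-z+x^2-\beta$ is convex and strictly quasi-convex. The level curves of $\Psi$ are the graphs $z=1+x^2-\beta-c\cosh x$, along which $z''=2-\beta''-\psi\ge1/2$. As $\del_z\Psi<0$, the function $\Psi$ is strictly quasi-convex as well.

\subsection{Focusing Flows}
The flow of $\nabla\Psi$ moves points towards $x=0$, and for $|x|\le5L$ the flow of $\nabla\psi$ is vertical. We let the first one dominate up to a fixed level of $\Psi$, and the second one afterwards.

\begin{lemma}[Focusing]\label{lem:focus}
For all large $L$ there is a strictly quasi-convex function $\phi$ on $\Omega$ with the following properties.
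\begin{enumerate}
\item[(i)] $\phi>0$ where $\psi>0$, and $\phi$ is a positive multiple of $\Psi$ near $\{\psi=0\}$. At each point, $\nabla\phi$ is a combination of $\nabla\psi$ and $\nabla\Psi$ with nonnegative coefficients.
\item[(ii)] There is an increasing affine function $b$ such that $\phi=b(\psi)$ where $\psi\ge1-2q_*$, and $\phi\le b(1-2q_*)$ elsewhere.
\item[(iii)] Let $t:=\phi+(d-1)\psi$. The gradient line of $t$ starting at $(s,1)$, $|s|\le4L$, stays in $|x|\le4L$, descends to $y=y_*/2$, and is vertical for $y\le y_*$. If it passes through $(X(s),y_*)$, then $X(0)=0$, $X(4L)\ge2$, and
\[
|X(s)-1|\le Ce^{-L}y_*\qquad\text{for }s\in[2L,3L],
\]
with an absolute constant $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c:=1/\cosh1$, and let $N$ be large depending on $L$ and $d$. Choose a smooth function $a$ with $a(0)=0$, $a'>0$, $a'=N$ on $[0,c]$, and $a'=1/N$ on $[c+1/N,\infty)$. Let $b$ be affine with $b(1-3q_*)=-1$ and $b(1-2q_*)=1+\max_\Omega a(\Psi)$. By \eqref{eq:finsler} there is a $\kappa\ge1$ such that $e^{\kappa a(\Psi)}$ and $e^{\kappa b(\psi)}$ have positive definite Hessians.

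Let $\mathsf M$ be a regularized maximum. That is, $\mathsf M$ is a smooth convex function on $\R^2$ whose partial derivatives are nonnegative with sum $1$, and $\mathsf M(u,v)\ge\max(u,v)$ with equality for $|u-v|\ge1/2$. Put
\[
\phi:=\kappa^{-1}\log\mathsf M\big(e^{\kappa a(\Psi)},e^{\kappa b(\psi)}\big).
\]
The argument of the logarithm has positive definite Hessian and negative $z$-derivative, so $\phi$ is strictly quasi-convex. We have $\phi=a(\Psi)$ where $\psi\le1-3q_*$, and $\phi=b(\psi)$ where $\psi\ge1-2q_*$. Everywhere,
\[
\nabla\phi=\theta_1a'(\Psi)\nabla\Psi+\theta_2b'\nabla\psi,\qquad0\le\theta_1\le1,\quad\theta_2\ge0 .
\]
This gives (i), and the monotonicity of $\mathsf M$ completes (ii).

For $|x|\le5L$ put $q:=y^2$, $A:=\theta_1a'(\Psi)/\cosh x$ and $A':=\theta_2b'+d-1\ge1$. Then
\[
\nabla t=\big(-A(1-q)\tanh x,\ -2y(A+A')\big).
\]
So $q$ decreases along gradient lines and can serve as their parameter, with
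\begin{equation}\label{eq:ode}
\frac{\d x}{\d q}=\vartheta\,\frac{(1-q)\tanh x}{4q},\qquad\vartheta:=\frac A{A+A'}\in[0,1).
\end{equation}
As $q$ decreases, $|x|$ does not increase and $\Psi$ increases. For $q\le2q_*$ we have $A=0$, so the lines are vertical. The line $x=0$ is a gradient line. For $s>0$, equation \eqref{eq:ode} integrates to
\begin{equation}\label{eq:sinh}
\sinh^4x=\sinh^4s\cdot\exp\Big(-\int_q^1\vartheta\,\frac{1-q'}{q'}\,\d q'\Big)\ge q\,\sinh^4s .
\end{equation}
In particular $\sinh^4X(4L)\ge e^{-14L}\sinh^4(4L)$, which gives $X(4L)\ge2$ for large $L$.

Now let $s\in[2L,3L]$. As long as $\Psi\le c$ and $q\ge3q_*$, we have $A\ge N/\cosh(4L)$ and $A'=d-1$, so $\vartheta\ge1-1/L$ for large $N$. On this part of the line, \eqref{eq:sinh} gives $\sinh^4x\le e^{15}q\sinh^4s$. If this part reached $q=3q_*$, we would have $\sinh^4x\le3e^{15-2L}$ there, and hence $\Psi=(1-3q_*)/\cosh x>c$ for large $L$. So the line crosses the level $\Psi=c$ at some $q_1>3q_*$.

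At the crossing, $\cosh x=(1-q_1)\cosh1$, so $x\le1$. By the lower bound in \eqref{eq:sinh}, $q_1\le Ce^{-8L}$. From then on $x\le1$. While $\Psi\le c+1/N$, we have $\cosh x\ge(1-q_1)/(c+1/N)$ and therefore $x\ge1-C(q_1+1/N)$. Afterwards $\vartheta\le A\le1/N$, so by \eqref{eq:ode} the further change of $x$ is at most $\log(1/q_*)/(4N)\le4L/N$. If also $N\ge Le^{8L}$, we conclude that $|X(s)-1|\le Ce^{-8L}=Ce^{-L}y_*$.
\end{proof}

\subsection{Averaging of Harmonic Functions}
We now turn this flow into a strong drift which stops at $y=y_*$. We use the two profiles
\[
H(u):=1+c_0\int_0^u\eta(v)e^v\,\d v,\qquad Q(u):=1+u+\int_0^u(u-v)\big(1-\eta(v)\big)e^v\,\d v,
\]
where $c_0^{-1}=e-\int_0^1\eta(v)e^v\,\d v$. Then $H=1$ on $(-\infty,1/3]$, $H''\ge H'\ge0$, and $H(u)=c_0e^u$ for $u\ge1$. The function $Q$ is increasing and convex, equals $e^u$ for $u\le1/3$, and is affine for $u\ge1$.

Let $\phi_1:=\phi$, $\phi_2:=\psi$, $T_1:=b(1-q_*)$ and $T_2:=1-q_*$. By Lemma~\ref{lem:focus}\,(ii), the sets $\{\phi_1\ge T_1\}$ and $\{\phi_2\ge T_2\}$ coincide. For a large parameter $\lambda$ and $j=1,2$, define on $\Omega$
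\[
k_j:=\begin{cases}H(\lambda\phi_j)&\text{if }\phi_j\le T_j,\\ c_0e^{\lambda T_j}Q\big(\lambda(\phi_j-T_j)\big)&\text{if }\phi_j\ge T_j .\end{cases}
\]
Put $k_j:=1$ where $\psi\le0$, and $k_3=\dots=k_d:=k_2$. These functions are smooth. Let $D_{L,\lambda}$ be the union of $D$ and the part $y\ge y_*/2$ of the end, with the metric \eqref{eq:metric} over the collar for $y\le1$, and with $g_L$ elsewhere. The metric differs from $g_L$ only where $y<1$ and $|\xi|<5.5$.

\begin{lemma}[Geometry of the Layer]\label{lem:layer}
For large $L$ and all sufficiently large $\lambda$, depending on $L$, the manifold $D_{L,\lambda}$ is an enlargement of $D$. It contains $D_L$ and satisfies $\Delta r\ge F'/F$ for $r\ge0$.
\end{lemma}
\begin{proof}
Where $0\le\phi_j\le T_j$, inequality \eqref{eq:finsler} gives
\[
D^2k_j\ge\lambda H'(\lambda\phi_j)\big(D^2\phi_j+\lambda\,\d\phi_j\otimes\d\phi_j\big)\ge0
\]
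for large $\lambda$. Where $\phi_j\ge T_j$, the function $k_j$ is an increasing convex function of $\psi$, and hence convex. The other hypotheses of Lemma~\ref{lem:curv} follow from \eqref{eq:acute} and Lemma~\ref{lem:focus}\,(i). So $\sec<-1$ everywhere.

We still have $|\nabla r|=1$. For $r\ge R-1$ the principal curvatures of the level sets of $r$ are $2$ or $2+\del_r\log k_j\ge2$. This gives the condition on the boundary and the bound on $\Delta r$. Finally, $\Delta r=2(n-1)$ for $R-1\le r\le R$, so $\chi=\eta(r-R+1)$ is as required in Definition~\ref{def:ball}.
\end{proof}

The next result says that, on the sphere $r=R$, positive harmonic functions are weakly almost constant along the arcs $[2,3]\times\{w\}$.

\begin{proposition}[Averaging Along Arcs]\label{prop:avg}
Let $\alpha\in C_c^\infty((2,3))$ with $\int\alpha>0$, and let $\omega$ be a smooth positive function on $\T$. For all large $L$,
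\[
\liminf_{\lambda\to\infty}\ \inf_{u\in H_1^+(D_{L,\lambda})}\int\alpha(\xi)\,\omega(w)\,u(R,\xi,w)\,\d\xi\,\d w\ge0 .
\]
\end{proposition}
\begin{proof}
Fix $L$, and consider any sequence $\lambda\to\infty$ and any $u_\lambda\in H_1^+(D_{L,\lambda})$. Constants may depend on $L$, $\alpha$ and $\omega$, but not on $\lambda$, unless we say otherwise.

\emph{Reduction to the plane.} Put $U_\lambda(x,y):=\int_\T u_\lambda\,\omega\,\d w$. Integrating the Laplace equation of \eqref{eq:metric} against $\omega$ gives
\begin{equation}\label{eq:plane}
\Div(W\nabla U_\lambda)+WVU_\lambda=0,\qquad W:=y^{-d}k_1k_2^{d-1},
\end{equation}
where
\[
V=U_\lambda^{-1}\sum_j(Lk_j)^{-2}\int_\T u_\lambda\,\del_{w_j}^2\omega\,\d w .
\]
Since $u_\lambda>0$ and $|\del_{w_j}^2\omega|\le C\omega$, we have $|V|\le C\max_jk_j^{-2}\le C$.

\emph{Transport.} On the region swept out by the gradient lines of Lemma~\ref{lem:focus}\,(iii), we use the coordinates $(t,s)$. They are smooth, orthogonal and independent of $\lambda$, and they range over a rectangle $[0,T']\times Y$ with $Y=[-4L,4L]$. The values $t=0$, $t=T:=T_1+(d-1)T_2$ and $t=T'$ correspond to $y=1$, $y=y_*$ and $y=y_*/2$. Write $\d x^2+\d y^2=J_1^2\d t^2+J_2^2\d s^2$ and put
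\[
\rho(t):=\begin{cases}e^{\lambda t}&\text{for }t\le T,\\ e^{\lambda T}\big(1+\lambda(t-T)\big)^d&\text{for }t\ge T,\end{cases}\qquad\hat W:=W/\rho .
\]
Then \eqref{eq:plane} takes the form \eqref{eq:drift} with $\sigma=\rho$, $p=\hat WJ_2/J_1$, $a=\hat WJ_1/J_2$, and potential $\hat WJ_1J_2V$.

To verify \eqref{eq:coef}, it suffices to bound $\hat W$, $1/\hat W$ and the first two $s$-derivatives of $\hat W$. For $t\le T$,
\[
\hat W=y^{-d}\,\hat H(\lambda\phi_1)\,\hat H(\lambda\phi_2)^{d-1},\qquad\hat H(u):=e^{-u}H(u),
\]
and $\hat H$ is positive, and constant for $u\ge1$. The quotients $\phi_j/t$ are smooth and positive on the closed rectangle, by Lemma~\ref{lem:focus}\,(i). So wherever $\lambda\phi_j\le1$, we have $\lambda t\le C$ and $|\del_s^i(\lambda\phi_j)|\le C\lambda t\le C$ for $i=1,2$. This gives the bounds for $t\le T$. For $t\ge T$, the function $\hat W$ depends only on $t$. It is bounded above and below because $\phi_j-T_j$ is a fixed positive multiple of $t-T$ and $Q(u)$ is comparable to $1+u$ for $u\ge0$.

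At $t=0$ we have $s=x$ and $p\,\del_tU_\lambda=-\del_yU_\lambda$. The manifold $D_L$ does not depend on $\lambda$, so Lemma~\ref{lem:bdry} on $D_L$ gives \eqref{eq:init}. Since $d\ge2$,
\[
\rho(t)\int_t^\infty\frac{\d t'}{\rho(t')}\le\frac2\lambda+(t-T)_+,\qquad\text{and so}\qquad\theta(\tau)\le\frac C\lambda+(\tau-T)_+^2 .
\]
For $\tau\ge T$, let $y(\tau)$ be the value of $y$ on the level $t=\tau$. Lemma~\ref{lem:transport} now gives a $\tau_0>T$ such that
\begin{equation}\label{eq:carry}
\Big|\int f(s)\Big(U_\lambda\big(X(s),y(\tau)\big)-U_\lambda(s,1)\Big)\,\d s\Big|\le C(f)\big(\lambda^{-1}+(\tau-T)^2\big)
\end{equation}
for all large $\lambda$, all $\tau\in[T,\tau_0]$ and all $f\in C_c^2((-4L,4L))$.

\emph{The limit.} The map $X$ is a diffeomorphism of $Y$ onto an interval containing $[0,2]$. Taking a cutoff function for $f$ in \eqref{eq:carry}, we see that
\begin{equation}\label{eq:slices}
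\int_{|x-1|<y_*}U_\lambda(x,y)\,\d x\le C\qquad\text{for }y(\tau_0)\le y\le y_* .
\end{equation}
On compact subsets of the rectangle $\{|x-1|<y_*,\ y_*/2<y<y_*\}$, the potential $V$ tends to $0$ uniformly, and $\lambda^{-d}e^{-\lambda T}W$ converges smoothly to a positive multiple of $(y_*^2/y-y)^d$. By \eqref{eq:slices}, the Harnack inequality and interior estimates, a subsequence of $U_\lambda$ converges there locally uniformly to some $U\ge0$. After the change of variables $(x,y)\mapsto(x-1,y)/y_*$, this limit satisfies the hypotheses of Lemma~\ref{lem:wall}.

For large $L$, Lemmas~\ref{lem:wall} and~\ref{lem:focus}\,(iii) give
\[
|U(X(s),y_*)-U(1,y_*)|\le C_1e^{-\delta L}\,U(1,y_*)\qquad\text{for }s\in[2L,3L],
\]
where $C_1$ and $\delta$ depend only on $d$. In \eqref{eq:carry} take $f(s)=\alpha(s/L)$, let $\lambda\to\infty$ along the subsequence, and then let $\tau\downarrow T$. We obtain
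\[
\lim\int\alpha(\xi)\,U_\lambda(L\xi,1)\,\d\xi=\int\alpha(\xi)\,U\big(X(L\xi),y_*\big)\,\d\xi\ge U(1,y_*)\Big(\int\alpha-C_1e^{-\delta L}\int|\alpha|\Big).
\]
The last factor is positive once $L$ exceeds a bound depending only on $\alpha$ and $d$. The sequence was arbitrary, so the assertion follows.
\end{proof}

\section{Realization of Simplices}\label{sec:real}

\subsection{Imposing Linear Inequalities}
For a compact set $A$ we write $\|\cdot\|_A$ for the supremum norm, and $\mu(u)=\int u\,\d\mu$ for a finite signed measure $\mu$ on $A$.

\begin{proposition}[Imposing One Inequality]\label{prop:key}
Let $D$ be a convex ball and $A\ni o$ a compact subset of its interior. Let $h_1,\dots,h_m\in H^+(D)$ have sum $1$, and let $\mu$ be a finite signed measure on $A$ with $\mu(h_i)>0$ for all $i$. For every $\epsilon>0$ there are an enlargement $D'$ and functions $h_1',\dots,h_m'\in H^+(D')$ with sum $1$ such that
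\[
\|h_i'-h_i\|_A\le2\epsilon\quad\text{for all }i,\qquad\mu(u)\ge0\quad\text{for all }u\in H^+(D').
\]
\end{proposition}
\begin{proof}
Choose $\epsilon'>0$ so small that $\mu':=\mu-2\epsilon'\delta_o$ is still positive on each $h_i$. Let $\nu:=\int P(x,\cdot)\,\d\mu'(x)$, so that $\mu'(u)=\int_\Sigma u\,\nu$ for $u\in H^+(D)$. Apply Lemma~\ref{lem:collar} to $h_i|_\Sigma$, $\nu$, $\epsilon$ and $\mathcal P=\{P(x,\cdot):x\in A\}$. With the resulting collar, choose $\gamma$ as in Section~\ref{sec:focus} and identify densities with functions by means of $\vol_\gamma$. We shall take $D'=D_{L,\lambda}$, choosing first $L$ and then $\lambda$ large.

\emph{The inequality.} By Lemma~\ref{lem:collar}\,(i) and (ii), there is a cutoff function $\zeta\in C_c^\infty((2,3))$ with $0\le\zeta\le1$ such that $\nu\ge\zeta\nu$ on $\Sigma$ and $\int\zeta(\xi)\nu(\xi,w)\,\d\xi>0$ for all $w$. Let $\epsilon''>0$ be smaller than the minimum of these integrals. Choose finitely many points $w^l\in\T$ and smooth strictly positive functions $\omega_l$ on $\T$ with sum $1$ such that
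\[
\Big|\nu(\xi,w)-\sum_l\nu(\xi,w^l)\,\omega_l(w)\Big|\le\epsilon''\qquad\text{on }[2,3]\times\T .
\]
A fine partition of unity, perturbed to be strictly positive, has this property. Put $\alpha_l:=\zeta\cdot(\nu(\cdot,w^l)-\epsilon'')$. Then $\int\alpha_l>0$, and $\nu\ge\nu_0:=\sum_l\alpha_l\omega_l$ on $\Sigma$.

For large $L$ and then large $\lambda$, Corollary~\ref{cor:radial} and Proposition~\ref{prop:avg} show that every $u\in H_1^+(D')$ satisfies
\[
\mu'(u)\ge\int_\Sigma u(0,\cdot)\,\nu_0\ge\int_\Sigma u(R,\cdot)\,\nu_0-\epsilon'\ge-2\epsilon' .
\]
This means $\mu(u)\ge0$.

\emph{The surviving functions.} Choose smooth positive functions $f_i$ on $\Sigma$ with sum $1$ such that $f_i=\ell_i(w)$ for $|\xi|\le5.6$. They do not depend on $L$ or $\lambda$. Let $h_i'$ be the harmonic function on $D'$ with boundary values $f_i$. These functions are positive and have sum $1$.

Let $v_i$ be the continuous function on $D'$ which equals $f_i$ on each level set of $r\ge0$ and is harmonic in $D$. By Lemma~\ref{lem:collar}\,(iii), $\|v_i-h_i\|_A\le\epsilon$. Where the metric is $g_L$ and $r>0$, we have $\Delta v_i=F^{-2}\Delta_{\gamma_r}f_i$. Where it was modified, $\Delta v_i=F^{-2}\sum_jk_j^{-2}\del_{w_j}^2\ell_i$. Hence there is a constant $C$, independent of $L$ and $\lambda$, which bounds both $F|\Delta v_i|$ for $r>0$ and the jump of $\del_rv_i$ across $\Sigma$.

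Put $B(r):=\int_r^\infty(1+s)F(s)^{-1}\,\d s$ for $r\ge0$, and $B:=B(0)$ on $D$. Since $\Delta r\ge F'/F$, we have $\Delta B\le-1/F$ for $r>0$, and $\del_rB$ jumps by $-1$ across $\Sigma$. So both functions $CB\pm(v_i-h_i')$ are superharmonic on $D'$ and nonnegative on $\del D'$. It follows that $|v_i-h_i'|\le CB(0)$. By Lemma~\ref{lem:end}\,(iii), this is at most $\epsilon$ for large $L$.
\end{proof}

By a \emph{standard simplex} we mean the set of probability vectors in some $\R^m$, with the $\ell^1$-distance. A point is \emph{positive} if all its coordinates are positive. Affine maps between standard simplices are $1$-Lipschitz.

\begin{corollary}[Approximation by a Finite Simplex]\label{cor:step}
Let $D$ and $A$ be as above. Let $\K$ be a standard simplex and $a:\K\to H_1^+(D)$ an affine map with $a(p)=1$ for a positive point $p$. For every $\epsilon>0$ there are an enlargement $D'$ and an affine map $a':\K\to H_1^+(D')$ such that
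\begin{enumerate}
\item[(i)] $a'(p)=1$ and $\|a'(t)-a(t)\|_A\le\epsilon$ for all $t\in\K$;
\item[(ii)] for every $u\in H_1^+(D')$ there is a $t\in\K$ with $\|u-a(t)\|_A<\epsilon$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $e_i$ be the vertices of $\K$ and put $h_i:=p_i\,a(e_i)$. These functions have sum $1$. By the Harnack inequality, the restrictions to $A$ of the normalized positive harmonic functions on the interior of $D$ form a compact subset of $C(A)$. Let $\mathcal B$ be the compact set of those at distance at least $\epsilon$ from $a(\K)$.

For each $u\in\mathcal B$, the Hahn--Banach theorem gives a measure $\mu$ on $A$ which is positive on $a(\K)$ and has $\mu(u)<0$. Here we absorb the separating constant by adding a multiple of $\delta_o$. By compactness, there are finitely many measures $\mu_1,\dots,\mu_J$, positive on $a(\K)$, such that every element of $\mathcal B$ is negative on one of them.

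Apply Proposition~\ref{prop:key} to these measures in turn, with the same set $A$. We take the errors so small that all $\mu_j$ stay positive on the successive approximations of the $h_i$. An inequality, once imposed, persists in further enlargements. So the final ball $D'$ satisfies (ii), and it carries positive harmonic functions $h_i'$ with sum $1$ which are as close to $h_i$ on $A$ as we wish.

It remains to restore the values at $o$. For small $\tau>0$, put
\[
h_i'':=(1-\tau)h_i'+p_i-(1-\tau)h_i'(o).
\]
If $|h_i'(o)-p_i|\le\tau p_i$, these functions are positive. They have sum $1$, and $h_i''(o)=p_i$. The map $a'(t):=\sum_it_ih_i''/p_i$ satisfies (i) when $\tau$ and the errors are small.
\end{proof}

\subsection{Projective Limits}
We use the following theorem of Lazar and Lindenstrauss \cite[Corollary to Theorem~5.2]{LL71}: every nonempty metrizable Choquet simplex is affinely homeomorphic to the projective limit of a sequence of standard simplices with affine bonding maps. We need the marked point to be positive at every level.

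\begin{lemma}[Positive Threads]\label{lem:thread}
Let $\K$ be a metrizable Choquet simplex and $s^*\in\K$. There are standard simplices $\K_0,\K_1,\dots$, with $\K_0$ a point, and affine maps $\pi_k:\K_{k+1}\to\K_k$, such that $\K$ is affinely homeomorphic to $\varprojlim\K_k$ and $s^*$ corresponds to a sequence $(p_k)$ of positive points.
\end{lemma}
\begin{proof}
Start with any such system $(\K_k,\pi_k^0)$, without the positivity requirement, and write $s^*=(s_k^*)$. Let $\K_k$ have $m_k$ vertices and barycenter $c_k$. Choose $\delta_k\in(0,2^{-k}]$ with $\delta_{k+1}\le\delta_k/m_k$, and put
\[
p_k:=(1-\delta_k)s_k^*+\delta_kc_k,\qquad\pi_k:=(1-\delta_k)\pi_k^0+\delta_kc_k+(1-\delta_k)\delta_{k+1}\big(s_k^*-\pi_k^0c_{k+1}\big).
\]
The constant part of $\pi_k$ is a nonnegative vector of total mass $\delta_k$. So $\pi_k$ maps into $\K_k$ and is within $2\delta_k$ of $\pi_k^0$. Moreover $\pi_kp_{k+1}=p_k$.

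For a thread $s$ of the old system, the limits $\lim_{l\to\infty}\pi_k\cdots\pi_{l-1}s_l$ exist uniformly in $s$. They form a thread of the new system whose $k$-th entry is within $2\sum_{l\ge k}\delta_l$ of $s_k$. Two threads of one system coincide if the distance of their $k$-th entries tends to $0$. Hence this continuous affine map takes $s^*$ to $(p_k)$, and the same construction with the two systems exchanged is its inverse.
\end{proof}

\begin{theorem}[Realization of Simplices]\label{thm:main}
Let $n\ge4$, let $\K$ be a nonempty metrizable Choquet simplex, and let $s^*\in\K$. Every $n$-dimensional convex ball $D$ is contained isometrically in a complete, simply connected, stochastically complete $n$-manifold $M$ with $\sec<-1$ for which there is an affine homeomorphism
\[
\Phi:\K\longrightarrow S_\Delta(M)\qquad\text{with}\qquad\Phi(s^*)=1 .
\]
\end{theorem}
\begin{proof}
Write $\K=\varprojlim\K_k$ and $s^*=(p_k)$ as in Lemma~\ref{lem:thread}. We construct successive enlargements $D=D_0\subset D_1\subset\cdots$ and injective affine maps $a_k:\K_k\to H_1^+(D_k)$ with $a_k(p_k)=1$. We start with $a_0=1$.

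\emph{The inductive step.} Given $D_k$ and $a_k$, choose a compact set $A_k$ in the interior of $D_k$ which contains $o$ and, for $k\ge1$, all of $D_{k-1}$. Since $a_k$ is injective and $\K_k$ is finite-dimensional, we can take $A_k$ so large that
\begin{equation}\label{eq:inj}
|t-t'|\le C_k\|a_k(t)-a_k(t')\|_{A_k}\qquad\text{for }t,t'\in\K_k,
\end{equation}
with some $C_k\ge1$. Put $\epsilon_k:=2^{-k}/\max_{j\le k}C_j$. Corollary~\ref{cor:step} with error $\epsilon_k/2$ gives an enlargement $D_{k+1}$ and a map $a_k':\K_k\to H_1^+(D_{k+1})$. In particular,
\begin{equation}\label{eq:onto}
\text{every }u\in H_1^+(D_{k+1})\text{ is within }\epsilon_k\text{ of }a_k(\K_k)\text{ in the norm }\|\cdot\|_{A_k}.
\end{equation}

The map $a_k'\pi_k$ takes $p_{k+1}$ to $1$, and we perturb it to make it injective. Let $m$ be the number of vertices of $\K_{k+1}$. Choose smooth harmonic functions $v_1,\dots,v_{m-1}$ on $D_{k+1}$ which vanish at $o$ and are linearly independent modulo the span of $a_k'(\K_k)$. This is possible because the harmonic functions on $D_{k+1}$ form a space of infinite dimension. Define $v_m$ by $\sum_j(p_{k+1})_jv_j=0$, and put
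\[
a_{k+1}(t):=a_k'(\pi_kt)+\tau\sum_jt_jv_j .
\]
If $a_{k+1}(t)=a_{k+1}(t')$, then $t-t'$ is a multiple of $p_{k+1}$ with coordinate sum $0$, so $t=t'$. For small $\tau>0$, the map $a_{k+1}$ takes values in $H_1^+(D_{k+1})$, sends $p_{k+1}$ to $1$, and satisfies
\begin{equation}\label{eq:cauchy}
\|a_{k+1}(t)-a_k(\pi_kt)\|_{A_k}\le\epsilon_k\qquad\text{for }t\in\K_{k+1}.
\end{equation}

\emph{The manifold.} Let $M:=\bigcup_kD_k$. It is simply connected and has $\sec<-1$. Extend the function $\chi$ of each enlargement $D_k\subset D_{k+1}$ by $1$, and let $\varrho$ be the sum of these functions. Then $\varrho$ is proper, and $|\nabla\varrho|,|\Delta\varrho|\le c_n$. The gradient bound shows that $M$ is complete. It is stochastically complete by Khas'minskii's test, which requires a function tending to $+\infty$ with $\Delta\varrho\le\varrho$ outside a compact set \cite[Section~6]{Gri99}.

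\emph{The homeomorphism.} The sets $A_k$ increase and exhaust $M$. By \eqref{eq:cauchy}, the limit $\Phi(s):=\lim_ka_k(s_k)$ exists locally uniformly on $M$, uniformly in $s=(s_k)\in\K$, and
\[
\|\Phi(s)-a_k(s_k)\|_{A_k}\le\bar\epsilon_k:=\sum_{l\ge k}\epsilon_l\le2^{1-k}/C_k .
\]
So $\Phi$ is a continuous affine map to $S_\Delta(M)$ with $\Phi(s^*)=1$.

If $\Phi(s)=\Phi(s')$, then \eqref{eq:inj} gives $|s_k-s_k'|\le2^{2-k}$ for all $k$. As the bonding maps are $1$-Lipschitz, $s=s'$.

Finally, let $u\in S_\Delta(M)$. By \eqref{eq:onto} there are $t_l\in\K_l$ with $\|u-a_l(t_l)\|_{A_l}\le\epsilon_l$. For $k<l$, inequality \eqref{eq:cauchy} gives
\[
\|u-a_k(\pi_k\cdots\pi_{l-1}t_l)\|_{A_k}\le\bar\epsilon_k .
\]
Along a diagonal subsequence of $l$, the points $\pi_k\cdots\pi_{l-1}t_l$ converge for every $k$. Their limits form a thread $s$ with $\Phi(s)=u$. Thus $\Phi$ is a continuous bijection from a compact space to a metrizable one, and hence a homeomorphism.
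\end{proof}

\subsection{Martin Boundaries}
Recall that the Martin boundary $\del_{\mathrm M}M$ is a closed subset of $S_\Delta(M)$ which contains the set $\del^0_{\mathrm M}M$ of extreme points. If $\omega$ is the harmonic measure, the bounded harmonic functions correspond to $L^\infty(\del^0_{\mathrm M}M,\omega)$. See \cite[Chapter~7]{Pin95} or \cite[Section~3.2]{KL22}.

\begin{corollary}[Prescribed Minimal Martin Boundary]
Let $n\ge4$, let $Z$ be a nonempty Polish space, and let $\omega$ be a Borel probability measure on $Z$. There is a complete simply connected $n$-manifold with $\sec\le-1$ whose minimal Martin boundary is homeomorphic to $Z$, by a homeomorphism which takes the harmonic measure to $\omega$.
\end{corollary}
\begin{proof}
By a theorem of Choquet and Haydon \cite{Hay75}, $Z$ is homeomorphic to the set of extreme points of a metrizable Choquet simplex $\K$. Let $s^*$ be the barycenter of $\omega$. Then $\omega$ is the unique measure on the extreme points which represents $s^*$. Apply Theorem~\ref{thm:main}, starting from a ball in the space of constant curvature $-4$.
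\end{proof}

\begin{corollary}[Examples]
For each $n\ge4$, each of the following occurs on a complete simply connected $n$-manifold with $\sec\le-1$.
\begin{enumerate}
\item[(i)] All positive harmonic functions are constant, and the Martin boundary is a single point.
\item[(ii)] For given integers $1\le k\le l$, the bounded harmonic functions form a space of dimension $k$, and the positive ones span a space of dimension $l$.
\item[(iii)] The minimal harmonic functions are dense in $S_\Delta(M)$, so that every normalized positive harmonic function is a Martin function.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), let $\K$ be a point. For (ii), take a simplex with $l$ vertices and let $s^*$ be the barycenter of $k$ of them. For (iii), take the Poulsen simplex, a metrizable simplex whose extreme points are dense \cite{LOS78}.
\end{proof}

\begin{corollary}[Generic Metrics]
For $n\ge4$, let $\mathcal M$ be the space of complete smooth metrics on $\R^n$ with $\sec\le-1$, with the topology of smooth convergence on compact sets. For every pair $(\K,s^*)$, the metrics which realize it are dense in $\mathcal M$. The metrics whose positive harmonic functions are all constant form a dense $G_\delta$ set.
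\end{corollary}
\begin{proof}
For $g\in\mathcal M$ and small $\epsilon>0$, every geodesic ball $D$ of $(1-\epsilon)g$ is a convex ball. The manifold in Theorem~\ref{thm:main} is obtained by attaching $[0,\infty)\times\del D$, so it is diffeomorphic to $\R^n$ by a map which is the identity on $D$. This proves density.

For rational points $x,x'$ and an integer $j\ge1$, consider the metrics which admit a positive harmonic function with $u(x')\ge(1+1/j)u(x)$. By the Harnack inequality and interior estimates they form a closed set. The union of these countably many sets consists exactly of the metrics with a nonconstant positive harmonic function.
\end{proof}

\subsection{Sharpness}
The hypotheses on $\K$ are necessary. On any connected noncompact Riemannian manifold, $S_\Delta(M)$ is compact and metrizable by the Harnack inequality, and it is a simplex because the cone of nonnegative harmonic functions is a lattice. Its extreme points form a $G_\delta$ set, and hence a Polish space. So Theorem~\ref{thm:main} describes all pairs $(S_\Delta(M),1)$ that occur, for each $n\ge4$.

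Under the bounded geometry conditions of \cite{KL22}, only the simplex of probability measures on $S^{n-1}$ is possible. Whenever $\K$ is a different simplex, our manifold violates these conditions and its curvature is unbounded below.

The theorem is false for $n=2$. By the Ahlfors--Schwarz lemma and uniformization, a simply connected surface with $\sec\le-1$ is conformally a disc, so its Martin boundary is a circle. For $n=3$ we have no result, since our layers need two independent warping functions over a two-dimensional base. We also do not prescribe the non-minimal part of the Martin boundary. Which closed sets between $\del^0_{\mathrm M}M$ and $S_\Delta(M)$ can occur as $\del_{\mathrm M}M$ is not decided here.

\phantomsection\end{document}
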